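\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{statementP}{Statement $\mathcal P$}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Rel}{\mathbf{R}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}

\title[Weak approximation up to a logarithm]{On the weak approximation of Sobolev maps up to a logarithm}
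\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak approximation conjecture of Bethuel and Hang--Lin predicted that, for integer $p$, a map $u\in W^{1,p}(M,N)$ is a weak limit of smooth maps unless a global topological obstruction prevents it. The conjecture is known to be false. We determine by how much it fails: it holds for all closed manifolds $M$ and $N$ as soon as $|Du|^p\log(e+|Du|)$ is integrable, and the logarithm cannot be replaced by any function of slower growth. Without extra integrability, we show that accuracy $\varepsilon$ in $L^p$ is reached by smooth maps of energy $o(\log(1/\varepsilon))$, and that this rate is optimal. We also prove the conjecture for maps which satisfy the scale invariant Morrey bound, and in particular for stationary $p$-harmonic maps.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Sobolev maps between manifolds are the natural competitors in variational problems with a pointwise constraint, such as those leading to harmonic maps. Schoen and Uhlenbeck \cite{SU} noticed in 1983 that they need not be strong limits of smooth maps. Bethuel \cite{Be91} and Hang and Lin \cite{HL2} later found the exact conditions for strong density in $W^{1,p}(M,N)$.

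When $p$ is an integer, weak convergence allows much more, because singularities can be cancelled by bubbles which concentrate in codimension $p$ at a finite cost. This is the basis of the theory of minimal connections and relaxed energies \cite{BCL,BBC}. It led to the conjecture that the only obstruction to weak approximation is a global topological one, which is absent on balls and spheres (see \cite{Be91} and \cite[Conjecture 7.1]{HL2}). Bethuel \cite{Be20} disproved the conjecture in $W^{1,3}(B^4,\Sph^2)$, and Detaille and Van Schaftingen \cite{DVS} did so for every integer $p\ge2$.

These counterexamples leave open what remains true for an arbitrary target. One problem is to find the integrability of the gradient which restores the conjecture. To our knowledge, it was not known whether any exponent below $p+1$ suffices, even for $p=3$ and $N=\Sph^2$. A second problem is to find how fast the energy of smooth approximations may have to grow when no extra integrability is available.

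We solve both problems. On the ball, the answer to the first is the following estimate for the relaxed energy $\Rel(u)$, valid for every closed target:
\begin{equation}\label{intro}
\Rel(u)\le C\int_{B^m}|Du|^p\log(e+|Du|)\,dx .
\end{equation}
The answer to the second is that energy $o(\log(1/\varepsilon))$ suffices for accuracy $\varepsilon$. Both answers are sharp for every integer $p\geq2$ and in every dimension $m>p$.

The strategy has a loose analogue in the work of Marchese and Stuvard \cite{MS} on currents modulo an integer, which builds on White's select representatives \cite{Wh79}. They pass to a polyhedral chain, choose a small representative of the multiplicity on each cell, and correct the boundary by moving multiples of the modulus along chains of cells. The resulting estimate does not depend on the mesh, and so it survives in the limit. For us, the elements of $\pi_p(N)$ take the place of the multiples of the modulus.

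Section \ref{S2} contains the background on Sobolev maps. In Section \ref{S3} we explain how to compute modulo bubbles, state the two problems precisely, and review earlier work. In Section \ref{S4} we reduce both problems to one polyhedral statement, prove it, and construct the examples which show that the logarithm is needed.

\section{Classical results on Sobolev maps}\label{S2}

Throughout, $M\subset\R^l$ and $N\subset\R^\nu$ are closed connected smooth submanifolds, $m=\dim M$, and $p$ is an integer with $2\le p<m$. The ball is treated in Subsection \ref{final}. Positive constants $c,C$ depend only on $M,N,p$, unless stated otherwise. We write $\Pi_M,\Pi_N$ for the nearest point projections, and we fix $\eta>0$ such that $\Pi_N$ is defined and $2$-Lipschitz on every ball of $\R^\nu$ of radius $4\eta$ centered on $N$.

\subsection{Energy and relaxed energy.}
If $X$ is a $k$-dimensional manifold or a finite union of $k$-dimensional boxes, we set $\E(f,X):=\int_X|Df|^p\,d\Ha^k$, where $Df$ is the tangential differential. For $k=p$ this quantity is conformally invariant. For $u\in W^{1,p}(M,N)$ we write $\E(u):=\E(u,M)$ and
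\[
\Rel(u,\varepsilon):=\inf\{\E(w): w\in C^\infty(M,N),\ \|w-u\|_{L^p}\le\varepsilon\},\qquad
\Rel(u):=\lim_{\varepsilon\to0}\Rel(u,\varepsilon).
\]
The \emph{relaxed energy} $\Rel(u)$ is finite exactly when $u$ is the weak limit of a sequence in $C^\infty(M,N)$. We also set
\[
\Lambda(u):=\sup_{x\in M,\ r>0}r^{p-m}\,\E(u,B_r(x))\in[0,\infty],
\]
where $B_r(x)$ is a geodesic ball.

Convolution in charts, a partition of unity and the Poincar\'e inequality give maps $u_\varepsilon\in C^\infty(M,\R^\nu)$ which converge to $u$ in $W^{1,p}$ and satisfy
\begin{equation}\label{moll}
|Du_\varepsilon(x)|+\varepsilon^{-1}\dist(u_\varepsilon(x),N)\le C\varepsilon^{-m}\int_{B_\varepsilon(x)}|Du| .
\end{equation}
If $u$ is Lipschitz, then $\Pi_N\circ u_\varepsilon\to u$ in $W^{1,p}$. It will therefore be enough to construct Lipschitz approximations. Finally, we put $q:=p-\frac12$ and
\[
G(x):=\sup_{r>0}\Big(\frac1{\Ha^m(B_r(x))}\int_{B_r(x)}|Du|^q\Big)^{1/q}.
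\]
Since $q<p$, the maximal theorem gives
\begin{equation}\label{max}
\int_M G^p\le C\,\E(u).
\end{equation}

\subsection{Cubical complexes.}
We fix a union $K$ of faces of a cube $[0,1]^d$ and a bi-Lipschitz homeomorphism $h\colon K\to M$. To obtain them, realize a smooth triangulation of $M$ in the standard simplex of $\R^d$ and apply $x\mapsto x/|x|_\infty$. Let $K_j$ be the subdivision of $K$ into closed cubes of side $r_j:=2^{-j}$, and let $K_j^k$ be its $k$-skeleton.

We use the homotopy extension property freely. We also use that a Lipschitz map from a subcomplex to $N$ which extends continuously to $K$ has a Lipschitz extension $K\to N$. The next lemma is the usual shrinking argument of \cite{Be91,HL2}.

\begin{lemma}\label{l:shrink}
Let $w\colon K\to N$ be Lipschitz, $j\geq0$ and $\kappa>0$. There is a Lipschitz map $w'\colon K\to N$, equal to $w$ on $K_j^p$, such that
\[
r_j^{m-k}\,\E(w',K_j^k)\le C r_j^{m-p}\,\E(w,K_j^p)+\kappa\qquad\text{for }p\le k\le m .
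\]
\end{lemma}

\begin{proof}
We treat $k=p+1,\dots,m$ in turn. Identify a $k$-cell $\sigma$ with $[-r_j/2,r_j/2]^k$ and let $\psi_t(x):=x/\max\{t,2|x|_\infty/r_j\}$ for $0<t<1$. Since $k>p$,
\[
\E(w\circ\psi_t,\sigma)\le t^{k-p}\,\E(w,\sigma)+Cr_j\,\E(w,\partial\sigma).
\]
Replace $w$ by $w\circ\psi_t$ on every $k$-cell, with $t$ small. The new map on $K_j^k$ is homotopic to the old one relative to $K_j^{k-1}$. Hence it has a Lipschitz extension to $K$, and we can proceed to $k+1$.
\end{proof}

\subsection{The topological obstruction.}\label{ss:top}
Fix a small $\delta>0$, depending only on $M$ and $h$. For $\xi$ in the unit ball of $\R^l$ let $h_\xi:=\Pi_M\circ(h+\delta\xi)$. From now on the parameter in \eqref{moll} runs through a sequence along which $\sum\|u_\varepsilon-u\|_{W^{1,p}}<\infty$. By Fubini's theorem and Morrey's embedding, for almost every $\xi$ the maps $u_\varepsilon\circ h_\xi$ converge uniformly on $K_0^{p-1}$ to a continuous representative of $u\circ h_\xi$. We call $u$ \emph{unobstructed} if, for almost every $\xi$, this limit extends to a continuous map $K\to N$.

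\begin{theorem}[White \cite{Wh88}, Hang and Lin {\cite[Sections 4 and 7]{HL2}}]\label{t:HL}
Whether $u$ is unobstructed does not depend on the choices above. If $\Rel(u)<\infty$, then $u$ is unobstructed. If $M$ is $(p-1)$-connected, then every $u\in W^{1,p}(M,N)$ is unobstructed.
\end{theorem}

\subsection{The local lemma.}
To choose many generic cells at once, we use the following result.

\begin{theorem}[Lov\'asz local lemma, cf. {\cite[Chapter 5]{AS}}]\label{t:LLL}
Consider $n$ events, each of which is independent of the family formed by all the others except at most $\Delta\ge1$ of them. If each has probability at most $1/(e(\Delta+1))$, then with probability at least $2^{-n}$ none of them occurs.
\end{theorem}

\section{Maps modulo bubbles}\label{S3}

Two maps from a $p$-cell to $N$ with the same boundary values differ, up to homotopy, by an element of $\pi_p(N)$. We first record what it costs to pass from one to the other. These facts combine the standard insertion of bubbles (see for instance \cite[Section 1]{Be20}) with elementary obstruction theory.

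\subsection{The norm of a bubble.}
For $\alpha\in\pi_p(N,y)$, let $\|\alpha\|$ be the infimum of $\E(f,B^p)$ over all Lipschitz maps $f\colon B^p\to N$ which equal $y$ on $\partial B^p$ and represent $\alpha$. If $f,g\colon\sigma\to N$ are continuous maps on a $p$-cell which agree on $\partial\sigma$, we denote by $d_\sigma(f,g)$ the map of a $p$-sphere obtained by gluing them.

\begin{lemma}\label{l:norm}
The following properties hold.
\begin{itemize}
\item[$(i)$] We have $\|0\|=0$, $\|-\alpha\|=\|\alpha\|$ and $\|\alpha+\beta\|\le\|\alpha\|+\|\beta\|$. The norm is invariant under a change of base point along any path. Hence $\|f\|$ is defined for every continuous map $f$ from a $p$-sphere to $N$, and depends only on its free homotopy class.
\item[$(ii)$] Let $A$ be a $(p+1)$-dimensional box whose side lengths differ by a factor of at most $2$. Then $\|f\|\le C\,\E(f,\partial A)$ for every Lipschitz $f\colon\partial A\to N$.
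\item[$(iii)$] Let $f\colon\sigma\to N$ be Lipschitz, let $g\colon\sigma\to N$ be continuous with $g=f$ on $\partial\sigma$, and let $\kappa>0$. Then $g$ is homotopic relative to $\partial\sigma$ to a Lipschitz map with energy at most $\E(f,\sigma)+\|d_\sigma(f,g)\|+\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
Symmetry follows by reflection, and subadditivity by placing rescaled representatives in disjoint balls. To change the base point along a Lipschitz path $\gamma$, rescale a representative to $B^p_t$ and use $\gamma(\log|x|/\log t)$ on $B^p\setminus B^p_t$. The additional energy is $O(|\log t|^{1-p})$, which tends to $0$ with $t$. This proves $(i)$.

A Lipschitz map on a $p$-dimensional domain can be made constant on a small ball of radius $t$, by collapsing that ball inside its double. This preserves the homotopy class and costs energy $O(t^p)$. For $(ii)$, rescale, identify $\partial A$ with $\Sph^p$ by a bi-Lipschitz map, make $f$ constant near a point, and project stereographically. For $(iii)$, make $f$ constant near an interior point $a$. Inserting there a suitable $\alpha\in\pi_p(N,f(a))$ produces the relative homotopy class of $g$, and then $d_\sigma(f,g)$ is freely homotopic to $\pm\alpha$. It suffices to insert an almost optimal representative.
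\end{proof}

\subsection{Moving bubbles along a homotopy.}
Let $f,g\colon K_j^p\to N$ be continuous, and let $\Phi$ be a homotopy from $f|_{K_j^{p-1}}$ to $g|_{K_j^{p-1}}$. For a $p$-cell $\sigma$, let $d_\sigma(f,\Phi,g)$ be the map on $\partial(\sigma\times[0,1])$ given by $f$ on the bottom, $\Phi$ on the sides, and $g$ on the top.

\begin{lemma}\label{l:move}
In this situation, let $F\colon K\to N$ be continuous with $F=g$ on $K_j^{p-1}$. Then there is a continuous $F'\colon K\to N$ with $F'=f$ on $K_j^{p-1}$ and
\[
\|d_\sigma(f,F')\|\le\|d_\sigma(f,\Phi,g)\|+\|d_\sigma(g,F)\|\qquad\text{for every $p$-cell $\sigma$ of $K_j$}.
\]
\end{lemma}

\begin{proof}
Extend $\Phi$ to a homotopy on $K$ which ends at $F$, and let $F'$ be its initial map. The extension shows that $d_\sigma(f,F')$ is homotopic to $d_\sigma(f,\Phi,F)$. Up to homotopy and orientation, the latter is obtained from $d_\sigma(f,\Phi,g)$ by inserting $d_\sigma(g,F)$ in the top face. Now apply Lemma \ref{l:norm}$(i)$.
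\end{proof}

\begin{lemma}\label{l:gen}
Let $Y$ be a finite $p$-connected cell complex whose cells are boxes, and let $\Theta\colon\Sph^p\to Y^p$ be continuous. There is a constant $C(\Theta)$ such that, for every continuous $V\colon Y^p\to N$,
\[
\|V\circ\Theta\|\le C(\Theta)\sum_{A}\|V|_{\partial A}\|,
\]
where $A$ runs through the $(p+1)$-cells of $Y$.
\end{lemma}

\begin{proof}
The skeleton $Y^p$ is simply connected and $\pi_p(Y^{p+1})=0$. Hence $\pi_p(Y^p)$ is generated by the boundaries of the $(p+1)$-cells. Write $\Theta$ as an integer combination of these, compose with $V$, and use Lemma \ref{l:norm}$(i)$.
\end{proof}

\subsection{Two questions on weak approximation.}
The conjecture recalled in the introduction asserts that $\Rel(u)<\infty$ for every unobstructed $u$. Since it is false, we consider the following quantitative versions of it. The formulation is ours.

\begin{question}\label{q1}
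How fast must a function $\Upsilon$ grow in order that, for every target $N$, every unobstructed $u\in W^{1,p}(M,N)$ with $\int_M\Upsilon(|Du|)<\infty$ be a weak limit of smooth maps?
\end{question}

\begin{question}\label{q2}
How fast can $\Rel(u,\varepsilon)$ diverge as $\varepsilon\to0$, if $u\in W^{1,p}(M,N)$ is unobstructed?
\end{question}

\subsection{Earlier results.}
The known weak density theorems restrict the target. Bethuel \cite{Be91} and Haj\l asz \cite{Ha} proved weak density when $N$ is $(p-1)$-connected. Pakzad and Rivi\`ere \cite{PR} treated further targets for $p=2$. For the singularities detected by $\pi_p(N)\otimes\mathbb Q$, Hardt and Rivi\`ere \cite{HR03,HR08} described the connections produced by a weakly convergent sequence of smooth maps. For a general target, the weak limits of smooth maps are strongly dense among the unobstructed maps \cite[Theorem 5.5]{HL3}, but this gives no bound on the relaxed energy. Van Schaftingen \cite{VS} showed that a limit of smooth maps with equi-integrable energy densities is a strong limit of smooth maps. Thus, in Question \ref{q1}, one cannot expect the approximating sequence to inherit the extra integrability.

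In the negative direction, Bethuel \cite{Be20} discovered that a lattice of Hopf singularities leads to branched transportation at the critical exponent, whose cost diverges logarithmically. Detaille and Van Schaftingen \cite{DVS} found the same phenomenon for $N=\T^{p+1}\#\T^{p+1}$, and for $N=\Sph^{2k}$ with $p=4k-1$. Our examples are a quantitative version of theirs. The main new fact is the upper bound, which shows that no target and no configuration of singularities can do worse.

\section{Main results}\label{S4}

Both questions will be answered by means of the following estimate.

\begin{theorem}\label{t:main}
There are a constant $C$ and a nondecreasing function $\Gamma\colon[0,\infty)\to[0,\infty)$, depending only on $M,N,p$, with the following property. For every unobstructed $u\in W^{1,p}(M,N)$ and every $\lambda\ge1$ there is $w\in C^\infty(M,N)$ such that
\begin{equation}\label{e:main}
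\begin{split}
\E(w)&+\lambda^p\|w-u\|_{L^p}^p\\
&\le\Gamma(\E(u))+C\min\Big\{\int_M|Du|^p\log\big(e+\min\{|Du|,\lambda\}\big),\ \Lambda(u)\,\E(u)\Big\}.
\end{split}
\end{equation}
If $M=\Sph^m$, one can take $\Gamma(t)=Ct$.
\end{theorem}

Two ideas from the literature enter the proof. Correcting one dyadic scale at a time, at the price of a logarithm, is used by Young \cite{Yo} as a first bound for lifts of cycles modulo an integer. Paying only for the locations and scales at which the map oscillates is familiar from Bethuel's bad cubes \cite{Be91} and from the degree estimates of Bourgain, Brezis and Mironescu \cite{BBM}.

\subsection{Reduction to a polyhedral statement.}
For $J\ge1$ let $W:=K\times[r_J,1]$. We regard $W$ as a cell complex with cells
\[
\sigma\times\{r_j\}\quad(0\le j\le J),\qquad \sigma\times[r_{j+1},r_j]\quad(0\le j<J),
\]
where $\sigma$ is a cell of $K_j$. For an $m$-cell $Q$ of $K_j$, $j<J$, we set $\widehat Q:=Q\times[r_{j+1},r_j]$. These boxes cover $W$, and each of them is a contractible subcomplex with a bounded number of cells.

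Given a Lipschitz map $v\colon W^p\to N$, we write $v_j:=v(\cdot,r_j)\colon K_j^p\to N$. We denote by $\Bad_j$ the set of $m$-cells $Q$ of $K_j$ such that
\[
\diam v(\widehat Q\cap W^{p-1})\ge\eta .
\]

\begin{statementP}
There are a constant $C$ and a nondecreasing function $\Gamma$, \emph{independent of $J$}, with the following property. Let $v\colon W^p\to N$ be Lipschitz, assume that $v_0|_{K_0^{p-1}}$ extends continuously to $K$, and let $\kappa>0$. Then there is a Lipschitz map $w\colon K\to N$ with $w=v_J$ on $K_J^{p-1}$ and
\begin{equation}\label{e:P}
\begin{split}
r_J^{m-p}\,\E(w,K_J^p)\le{}&\kappa+\Gamma\big(\E(v_0,K_0^{p-1})+\E(v_0,K_0^p)\big)+Cr_J^{m-p}\,\E(v_J,K_J^p)\\
&+C\sum_{j<J}r_j^{m-p}\sum_{Q\in\Bad_j}\E(v,\widehat Q\cap W^p).
\end{split}
\end{equation}
If $M=\Sph^m$, then $\Gamma(t)=Ct$.
\end{statementP}

To apply this statement we have to restrict $u$ to skeleta of all scales at once. To each $m$-cell $Q$ of $K_j$ we associate a ball $B_Q\subset M$ of radius $C_0r_j$ centered at a point of $h(Q)$, where $C_0$ is a large constant. For each $j$ these balls have bounded overlap, and $\Ha^m(B_Q)$ is comparable to $r_j^m$.

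\begin{lemma}\label{l:skeleton}
Let $u$ be unobstructed, $J\ge1$ and $0<\kappa<\eta$. There are $U\in C^\infty(M,\R^\nu)$ with $\|U-u\|_{L^p}\le\kappa$, and a Lipschitz map $P\colon W\to M$, such that:
\begin{itemize}
\item[$(i)$] $g:=P(\cdot,r_J)$ is a $C$-bi-Lipschitz homeomorphism of $K$ onto $M$;
\item[$(ii)$] for every $m$-cell $Q$ of $K_j$, $j<J$, every cell $\tau\subset\widehat Q$ of dimension $k\ge1$, and $s\in\{q,p\}$,
\[
r_j^{m-k}\int_\tau|D(U\circ P)|^s\,d\Ha^k\le C\int_{B_Q}|Du|^s ;
\]
\item[$(iii)$] $\dist(U\circ P,N)<\kappa$ on $W^p$;
\item[$(iv)$] for $v:=\Pi_N\circ U\circ P|_{W^p}$, the map $v_0|_{K_0^{p-1}}$ extends continuously to $K$.
\end{itemize}
\end{lemma}

\begin{proof}
Take independent random vectors, uniformly distributed in the unit ball of $\R^l$: one vector $\xi_0$, and one vector $\xi_{j,y}$ for each $1\le j\le J$ and each vertex $y$ of $K_j$. Define $\zeta\colon W\to\R^l$ as follows. Let $\zeta(\cdot,1)\equiv\xi_0$. For $j\ge1$, let $\zeta(\cdot,r_j)$ be the multilinear interpolation of the values $r_j\xi_{j,y}$ on the cells of $K_j$. Between consecutive levels, let $\zeta(x,t)$ be affine in $t$. Then $|\zeta(x,t)|\le t$ and $\zeta$ is $C$-Lipschitz. Set
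\[
P(x,t):=\Pi_M\big(h(x)+\delta\zeta(x,t)\big).
\]
The map $P$ is $C$-Lipschitz, and $g\circ h^{-1}$ differs from the identity of $M$ by a map with Lipschitz constant $O(\delta)$. As $\delta$ is small, $g\circ h^{-1}$ is uniformly bi-Lipschitz. It is onto by invariance of domain. Thus $(i)$ always holds.

For fixed $(x,t)$, one of the random vectors enters $\zeta(x,t)$ with a coefficient at least $ct$. Hence $h(x)+\delta\zeta(x,t)$ has density at most $Ct^{-l}$, and it lies within distance $\delta t$ of $M$. Integrating over the normal directions, we get
\begin{equation}\label{density}
\mathbb P\big(P(x,t)\in A\big)\le Ct^{-m}\Ha^m(A)\qquad\text{for every Borel set }A\subset M .
\end{equation}

Let $U:=u_\varepsilon$ with $\varepsilon\le r_J$. We take $C_0$ so large that $B_Q$ always contains the $r_j$-neighborhood of $P(\widehat Q)$. By \eqref{density}, \eqref{moll} and Jensen's inequality, the left-hand side in $(ii)$ has expectation at most $C\int_{B_Q}|Du|^s$. For each $Q$, consider the event that one of the inequalities $(ii)$ fails with a constant $C_1$. By Markov's inequality it has probability at most $C/C_1$. It depends only on the vectors attached to the vertices of $W$ in $\widehat Q$, where $\xi_0$ is attached to all vertices at height $1$. Each vector is involved in a bounded number of events. By Theorem \ref{t:LLL}, we can fix $C_1=C_1(M,N,p)$ so that $(ii)$ holds with probability at least some $c_J>0$, which is independent of $\varepsilon$.

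It remains to show that the probability of $(iii)$ and $(iv)$ tends to $1$ as $\varepsilon\to0$, with $J$ and $\kappa$ fixed. By \eqref{moll}, the $\varepsilon$-neighborhood of $\{\dist(u_\varepsilon,N)\ge\kappa\}$ is contained in $A_\varepsilon:=\{G\ge c\kappa/\varepsilon\}$. Since $G\in L^p$, we have $\Ha^m(A_\varepsilon)=o(\varepsilon^p)$. Choose a $c'\varepsilon$-net in $W^p$ with $O(\varepsilon^{-p})$ points, where $c'$ is small. If $(iii)$ fails, then $P$ maps a point of the net into $A_\varepsilon$. By \eqref{density}, this has probability $o(1)$.

Finally, $P(\cdot,1)=h_{\xi_0}$. By Subsection \ref{ss:top}, almost surely $u_\varepsilon\circ h_{\xi_0}$ converges uniformly on $K_0^{p-1}$ to the restriction of a continuous map $K\to N$. For small $\varepsilon$ its projection to $N$ is homotopic to this restriction, and therefore extends as well.
\end{proof}

\begin{proposition}\label{p:reduction}
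Statement $\mathcal P$ implies Theorem \ref{t:main}.
\end{proposition}

\begin{proof}
We may assume that $\E(u)>0$. Choose $J$ with $2^{J-1}\le\lambda<2^J$, and take $U,P,g,v$ from Lemma \ref{l:skeleton}. Here and in the other statements we choose $\kappa$ so small that all the errors it causes are at most $\E(u)$. Property $(ii)$ and the bounded overlap give
\begin{equation}\label{ends}
\E(v_0,K_0^{p-1})+\E(v_0,K_0^p)+\sum_{k=p}^m r_J^{m-k}\,\E(U\circ g,K_J^k)\le C\,\E(u).
\end{equation}
Apply Statement $\mathcal P$ and then Lemma \ref{l:shrink}. Using $(ii)$ once more, we obtain a Lipschitz map $w\colon K\to N$ with $w=v_J$ on $K_J^{p-1}$ and
\begin{equation}\label{X}
\sum_{k=p}^m r_J^{m-k}\,\E(w,K_J^k)\le CX,
\end{equation}
where
\[
X:=\Gamma(C\E(u))+\E(u)+\Sigma,\qquad \Sigma:=\sum_{j<J}\sum_{Q\in\Bad_j}\int_{B_Q}|Du|^p .
\]

The function $f:=w-U\circ g$ satisfies $|f|<\kappa$ on $K_J^{p-1}$. On every cell $\sigma$ of $K_J$, integration along segments gives
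\[
\int_\sigma|f|^p\le Cr_J\int_{\partial\sigma}|f|^p+Cr_J^p\,\E(f,\sigma).
\]
We apply this in dimensions $p,\dots,m$ and use \eqref{ends} and \eqref{X}. The result is $\int_K|f|^p\le Cr_J^pX$. Consequently, a smoothing of $w\circ g^{-1}$ makes the left-hand side of \eqref{e:main} at most $CX$.

We now estimate $\Sigma$. Let $Q\in\Bad_j$. The set $\widehat Q\cap W^{p-1}$ is connected, and it is a union of boundedly many $(p-1)$-cells. On one of them, say $\tau$, the oscillation of $v$ is at least $c$. Since $q>p-1$, Morrey's inequality and $(ii)$ yield
\[
c\le r_j^{q-(p-1)}\int_\tau|Dv|^q\le Cr_j^{q-m}\int_{B_Q}|Du|^q .
\]
Therefore
\begin{equation}\label{badG}
G\ge c\,2^j\quad\text{on }B_Q,\qquad\text{for every }Q\in\Bad_j .
\end{equation}
It follows that
\[
\Sigma\le C\sum_{j<J}\int_{\{G\ge c2^j\}}|Du|^p\le C\int_M|Du|^p\log\big(e+\min\{G,\lambda\}\big).
\]
For $a,b>0$ we have
\[
\log(e+\min\{b,\lambda\})\le\log(e+\min\{a,\lambda\})+\log^+(b/a),\qquad a^p\log^+(b/a)\le b^p .
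\]
Taking $a=|Du|$ and $b=G$, and using \eqref{max}, we conclude that
\[
\Sigma\le C\int_M|Du|^p\log\big(e+\min\{|Du|,\lambda\}\big).
\]
On the other hand, $\int_{B_Q}|Du|^p\le C\Lambda(u)\,2^{jp}\Ha^m(B_Q)$. Thus \eqref{badG} and \eqref{max} also give
\[
\Sigma\le C\Lambda(u)\sum_{j\ge0}2^{jp}\,\Ha^m(\{G\ge c2^j\})\le C\Lambda(u)\,\E(u).
\]
This proves \eqref{e:main}, with $C\Gamma(Ct)+Ct$ in place of $\Gamma(t)$.
\end{proof}

\subsection{Upper bounds in Questions \ref{q1} and \ref{q2}.}

\begin{proof}[Proof of Theorem \ref{t:main}]
In view of Proposition \ref{p:reduction}, we have to establish Statement $\mathcal P$.

\smallskip
\emph{Step 1: the select representative.} We define $V\colon W^p\to N$ on each $p$-cell $\tau$ of $W$. If $\diam v(\partial\tau)\ge\eta$, let $V:=v$ on $\tau$. Otherwise pick $y\in v(\partial\tau)$, let $R_y$ be the nearest point projection of $\R^\nu$ onto the closed ball of radius $\eta$ about $y$, and let $V:=\Pi_N\circ R_y\circ v$ on $\tau$. In this second case $|V-y|\le2\eta$ on $\tau$. The map $V$ is Lipschitz, it agrees with $v$ on $W^{p-1}$, and
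\begin{equation}\label{select}
\E(V,\tau)\le2^p\,\E(v,\tau)\qquad\text{for every $p$-cell }\tau .
\end{equation}

Let $Q$ be an $m$-cell of $K_j$, $j<J$, and let $A\subset\widehat Q$ be a $(p+1)$-cell. If $Q\notin\Bad_j$, then all $p$-cells of $\widehat Q$ fall under the second case. Hence $V(\partial A)$ lies in a ball of radius $3\eta$ centered on $N$, and $V|_{\partial A}$ is null-homotopic in $N$. If $Q\in\Bad_j$, we use Lemma \ref{l:norm}$(ii)$ and \eqref{select}. In summary,
\begin{equation}\label{charge}
\|V|_{\partial A}\|\le
\begin{cases}
0&\text{if }Q\notin\Bad_j,\\
C\,\E(v,\widehat Q\cap W^p)&\text{if }Q\in\Bad_j .
\end{cases}
\end{equation}

Set $V_j:=V(\cdot,r_j)$. We shall construct continuous maps $F_j\colon K\to N$ with $F_j=V_j$ on $K_j^{p-1}$, and estimate the numbers
\[
c_j(\sigma):=\|d_\sigma(V_j,F_j)\|,\qquad\sigma\text{ a $p$-cell of }K_j .
\]
Functions of $p$-cells are understood to vanish on cells of lower dimension.

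\smallskip
\emph{Step 2: the coarsest scale.} Suppose that $\E(v_0,K_0^{p-1})+\E(v_0,K_0^p)\le T$. Consider all Lipschitz maps $K_0^{p-1}\to N$ which have energy at most $T$ and extend continuously to $K$. They are equicontinuous by Morrey's inequality, so finitely many of them form an $\eta$-net in the uniform norm. Fix a Lipschitz extension to $K$ of each element of the net.

One of these extensions, say $F$, is within $\eta$ of $V_0$ on $K_0^{p-1}$. The homotopy $\Phi:=\Pi_N((1-t)V_0+tF)$ has energy at most $C(1+T)$ on $K_0^{p-1}\times[0,1]$. By Lemma \ref{l:norm}$(ii)$, the norms $\|d_\sigma(V_0,\Phi,F)\|$ are bounded in terms of $T$. Lemma \ref{l:move} now provides $F_0$ with
\begin{equation}\label{top}
\sum_\sigma c_0(\sigma)\le\Gamma(T),
\end{equation}
where $\Gamma$ depends only on $M,N,p$ and may be taken nondecreasing.

If $M=\Sph^m$, then $K$ is $p$-connected and we argue differently. Fix a homotopy $H\colon K_0^{p-1}\times[0,1]\to K_0^p$ from the inclusion to a vertex $z$, and take $F\equiv V_0(z)$ and $\Phi:=V_0\circ H$. Each $d_\sigma(V_0,\Phi,F)$ is the composition of $V_0$ with a fixed map of a $p$-sphere into $K_0^p$. Lemmas \ref{l:gen}, \ref{l:norm}$(ii)$ and \ref{l:move} then give \eqref{top} with $\Gamma(T)=CT$.

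\smallskip
\emph{Step 3: from one scale to the next.} Let $j<J$ and $r:=r_{j+1}$. Define $\varphi\colon\R\to\R$ by $\varphi(s):=2(s-r)_+$ on $[0,2r]$ and $\varphi(s+2r)=\varphi(s)+2r$. The map
\[
\rho_j(x):=(\varphi(x_1),\dots,\varphi(x_d))
\]
preserves each cell of $K_j$. It sends each cell of $K_{j+1}$ affinely onto a cell of $K_j$, possibly of lower dimension.

Let $H_j\colon K\times[0,1]\to W$ be the following homotopy from $x\mapsto(x,r_{j+1})$ to $x\mapsto(\rho_j(x),r_j)$. First move the coordinates $x_i$ linearly to $\varphi(x_i)$, \emph{one at a time}. Then raise the height from $r_{j+1}$ to $r_j$. Clearly $H_j(Q\times[0,1])\subset\widehat Q$ for every $m$-cell $Q$ of $K_j$. Moreover,
\[
H_j(K_{j+1}^{p-1}\times[0,1])\subset W^p .
\]
Indeed, a point of $K_{j+1}^{p-1}$ has at most $p-1$ coordinates outside $r\Z$, and $\varphi(r\Z)\subset2r\Z$. So at most $p$ coordinates are outside $r\Z$ during the first stage, and the second stage takes place in $K_j^{p-1}\times[r_{j+1},r_j]$.

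Apply Lemma \ref{l:move} on $K_{j+1}$ with
\[
f=V_{j+1},\qquad g=V_j\circ\rho_j,\qquad \Phi=V\circ H_j,\qquad F=F_j\circ\rho_j .
\]
If $\rho_j(\sigma)$ is a $p$-cell, then $\rho_j$ is injective on the $p$-cell $\sigma$. Otherwise $g=F$ on $\sigma$. We therefore obtain $F_{j+1}$ with
\begin{equation}\label{recursion}
c_{j+1}(\sigma)\le a_{j+1}(\sigma)+c_j(\rho_j(\sigma)),\qquad a_{j+1}(\sigma):=\big\|V\circ H_j|_{\partial(\sigma\times[0,1])}\big\| .
\end{equation}
To estimate $a_{j+1}(\sigma)$, choose an $m$-cell $Q\supset\sigma$ of $K_j$. Use Lemma \ref{l:gen} with $Y=\widehat Q$ and $\Theta=H_j|_{\partial(\sigma\times[0,1])}$. Up to translations and dilations only finitely many pairs $(Y,\Theta)$ occur, so the constant is uniform. By \eqref{charge},
\begin{equation}\label{sum_a}
\sum_\sigma a_{j+1}(\sigma)\le C\sum_{Q\in\Bad_j}\E(v,\widehat Q\cap W^p).
\end{equation}

\smallskip
\emph{Step 4: summation.} Set $a_0:=c_0$ and $\rho^j:=\rho_j\circ\dots\circ\rho_{J-1}$, where $\rho^J$ is the identity. Iterating \eqref{recursion}, we find
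\[
c_J(\sigma)\le\sum_{j=0}^J a_j(\rho^j(\sigma)).
\]
We claim that $\rho^j$ maps at most $C2^{(J-j)(m-p)}$ of the $p$-cells of $K_J$ onto a given $p$-cell $\tau$ of $K_j$. Since $\rho^j$ preserves the cells of $K_j$, such a cell $\sigma$ lies in one of the boundedly many $m$-cells $Q\supset\tau$. The map $\rho^j$ acts coordinate by coordinate, and in each dyadic interval of length $r_j$ it collapses all dyadic subintervals of length $r_J$ except the last one. Hence the $p$ nondegenerate factors of $\sigma$ are determined by $\tau$. Each of the other $m-p$ coordinates of $Q$ has at most $2^{J-j}+1$ possible values. This proves the claim.

Together with \eqref{top} and \eqref{sum_a}, the claim gives
\[
r_J^{m-p}\sum_\sigma c_J(\sigma)\le C\sum_{j=0}^Jr_j^{m-p}\sum_\tau a_j(\tau)
\le C\Gamma(T)+C\sum_{j<J}r_j^{m-p}\sum_{Q\in\Bad_j}\E(v,\widehat Q\cap W^p).
\]
Let $\kappa'>0$. By Lemma \ref{l:norm}$(iii)$, the restriction of $F_J$ to $K_J^p$ is homotopic, relative to $K_J^{p-1}$, to a Lipschitz map $w$ with
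\[
\E(w,\sigma)\le\E(V_J,\sigma)+c_J(\sigma)+\kappa'\qquad\text{for every $p$-cell }\sigma .
\]
Since $F_J$ is defined on all of $K$, the map $w$ has a Lipschitz extension $K\to N$. Summing over $\sigma$, using \eqref{select}, and taking $\kappa'$ small, we obtain \eqref{e:P}.
\end{proof}

\begin{corollary}\label{c:answers}
Let $u\in W^{1,p}(M,N)$.
\begin{itemize}
\item[$(i)$] Assume that $\int_M|Du|^p\log(e+|Du|)<\infty$, as is the case if $u\in W^{1,s}$ for some $s>p$. Then $u$ is a weak limit in $W^{1,p}$ of smooth maps if and only if it is unobstructed.
\item[$(ii)$] If $u$ is unobstructed, then $\Rel(u,\varepsilon)=o(\log(1/\varepsilon))$ as $\varepsilon\to0$.
\end{itemize}
\end{corollary}

\begin{proof}
In $(i)$, necessity is part of Theorem \ref{t:HL}, and sufficiency follows by letting $\lambda\to\infty$ in \eqref{e:main}. For $(ii)$, the right-hand side of \eqref{e:main} is $o(\log\lambda)$ by dominated convergence. Taking $\lambda=\varepsilon^{-2}$, we get $\|w-u\|_{L^p}\le\varepsilon$ for small $\varepsilon$, and $\E(w)=o(\log(1/\varepsilon))$.
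\end{proof}

\subsection{Optimality of the logarithm.}
Let $n:=p+1$. Let $\mathcal O\subset\R^n$ be the union of the open balls of radius $\frac14$ centered at the points of $(\Z+\frac12)^n$. In this subsection $N$ is the double of $N_0:=(\R^n\setminus\mathcal O)/\Z^n$. This is the target $\T^n\#\T^n$ of \cite{DVS}. The inclusion $\iota\colon N_0\to N$ and the folding map $\theta\colon N\to N_0$ are Lipschitz, and $\theta\circ\iota$ is the identity.

The next lemma combines the isoperimetric argument of \cite{DVS} with a discrete form of the critical irrigation bound of \cite{Be20}.

\begin{lemma}\label{l:log}
Let $L\ge2$ be an integer, let $b\in\R^n$, and let $f\colon[0,L+1]^n\to\R^n\setminus\mathcal O$ be Lipschitz. Then
\[
\int_{[0,L+1]^n}\big(1+|f(x)-x-b|^p+|Df|^p\big)\,dx\ge cL^n\log L .
\]
\end{lemma}

\begin{proof}
Denote the integrand by $\mu$ and the integral by $I$. By Fubini's theorem there is $a\in[0,1]^n$ such that, on the $p$-skeleton and on the $(p-1)$-skeleton of the unit grid in $a+[0,L]^n$, the map $f$ is differentiable almost everywhere and the integral of $\mu$ is at most $CI$.

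Let $\omega$ be a smooth $\Z^n$-periodic $n$-form, supported in $\mathcal O$, with integral $1$ over a unit cube. Let $H(t,x):=(1-t)(x+b)+tf(x)$. For an oriented $p$-cell $\sigma$ of the grid, set
\[
Z_\sigma:=H_\sharp(\cur{0,1}\times\cur\sigma),\qquad\beta(\sigma):=|\langle Z_\sigma,\omega\rangle| .
\]
The $p$-dimensional Jacobian of $H$ on $[0,1]\times\partial\sigma$ is at most $C|f-x-b|(1+|Df|)^{p-1}\le C\mu$. As $Z_\sigma$ is an integral $n$-current in $\R^n$ with compact support, the isoperimetric inequality \cite[4.2.10]{Fe} gives
\[
\beta(\sigma)^{p/n}\le C\,\Mass(\partial Z_\sigma)\le C\int_\sigma\mu+C\int_{\partial\sigma}\mu ,
\]
where $\Mass$ denotes mass. Hence $\sum_\sigma\beta(\sigma)^{p/n}\le CI$.

Let $R$ be a cube of side $\ell$ made of cells of the grid. By the homotopy formula, the sum of the $Z_\sigma$ over the oriented boundary of $R$ equals $f_\sharp\cur R-\cur{R+b}$. Since $f$ avoids $\mathcal O$, this current takes the value $-\ell^n$ on $\omega$. Thus
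\[
\sum_{\sigma\subset\partial R}\min\{\beta(\sigma),\ell^n\}\ge\ell^n .
\]
If $\ell\le L/2$, there are at least $(L/2)^n$ such cubes, and each $\sigma$ lies on the boundary of at most $2\ell^p$ of them. Therefore
\[
\sum_\sigma\min\{\beta(\sigma)/\ell,\ \ell^p\}\ge cL^n .
\]
Sum this over the powers of two $\ell\in[1,L/2]$. Splitting the sum at $\ell=\beta^{1/n}$ shows that $\sum_\ell\min\{\beta/\ell,\ell^p\}\le C\beta^{p/n}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:block}
There is $y_0\in N$ with the following property. For every large integer $k$ there is a Sobolev map $u^k\colon\R^m\to N$, equal to $y_0$ outside a compact subset of $(-1,2)^m$, such that $\|Du^k\|_{L^{p+1/2}}\le Ck$ and, for every Lipschitz $w\colon[0,1]^m\to N$,
\begin{equation}\label{block}
\int_{[0,1]^m}|w-u^k|^p\le ck^{-n}\quad\Longrightarrow\quad\E(w,[0,1]^m)\ge ck^p\log k .
\end{equation}
\end{lemma}

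\begin{proof}
Let $S\colon\R\to\R$ be the continuous function which equals $i$ on $[i-\frac14,i+\frac14]$ for each $i\in\Z$ and is affine in between. We let it act on vectors coordinatewise. Let $\Psi$ be $S$ followed by the radial projection of each unit lattice cube from its center onto its boundary. Then $\Psi(x)-x$ is periodic and bounded, $\Psi=0$ on $[-\frac14,\frac14]^n$, and $|D\Psi|\le C/\dist(\cdot,(\Z+\frac12)^n)$. Since $p+\frac12<n$, the periodic map $\bar\Psi:=\iota\circ(\Psi\bmod\Z^n)$ belongs to $W^{1,p+1/2}_{\rm loc}(\R^n,N)$. Put $y_0:=\bar\Psi(0)$.

Fix $\psi\in C_c^\infty((-1,2)^m,\R^n)$ with $\psi(x)=(x_1,\dots,x_n)$ on $[0,1]^m$, and set
\[
u^k(x):=\bar\Psi(a+k\psi(x)),\qquad a\in[-\tfrac14,\tfrac14]^n .
\]
Approximating $\bar\Psi$ by smooth periodic maps into $\R^\nu$ and using Fubini's theorem, we see that $u^k$ is a Sobolev map for almost every $a$, and that the average over $a$ of $\int|Du^k|^{p+1/2}$ is at most $Ck^{p+1/2}$. We fix $a$ for which this bound holds.

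Let $w$ satisfy the hypothesis of \eqref{block}, and let $\tilde w\colon[0,1]^m\to\R^n\setminus\mathcal O$ be a lift of $\theta\circ w$. For $z\in[0,1]^{m-n}$ and $y\in[0,k]^n$ set
\[
f(y):=\tilde w(y/k,z),\qquad\phi(y):=f(y)-\Psi(a+y).
\]
Then $\dist(\phi(y),\Z^n)\le C|w-u^k|(y/k,z)$. If $c$ is small, Chebyshev's inequality shows that $A:=\{\dist(\phi,\Z^n)>\frac14\}$ has measure at most $1$ for all $z$ in a set of measure at least $\frac12$. (When $m=n$, the variable $z$ is absent.)

Fix such a $z$. The gradient of $S\circ\phi$ vanishes almost everywhere outside $A$. Define $s>1$ by $\frac1s=\frac1p+\frac1n$. The Sobolev--Poincar\'e inequality, which is scale invariant for these exponents, gives $b\in\R^n$ with
\[
\|S\circ\phi-b\|_{L^p}\le C\|D(S\circ\phi)\|_{L^s}\le C|A|^{1/n}\|D\phi\|_{L^p}\le C\|D\phi\|_{L^p}.
\]
The functions $S\circ\phi-\phi$ and $\Psi(a+y)-y$ are bounded, and the energy of $\Psi(a+\cdot)$ on $[0,k]^n$ is at most $Ck^n$. Hence
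\[
\int_{[0,k]^n}|f(y)-y-b|^p\,dy\le Ck^n+C\,\E(f,[0,k]^n).
\]
For large $k$, Lemma \ref{l:log} with $L=k-1$ now yields $\E(f,[0,k]^n)\ge ck^n\log k$. Rescaling and integrating in $z$, we obtain \eqref{block}.
\end{proof}

We conclude by summing rescaled copies of these maps. This is the device used with Klein bottles in \cite{MS}, and in the uniform boundedness principles of \cite{HL3,MVS}.

\begin{proposition}\label{p:sharp}
Let $N$ be as above, and let $M$ be any closed connected manifold of dimension $m>p$.
\begin{itemize}
\item[$(i)$] If $\Upsilon\colon[0,\infty)\to[0,\infty)$ is nondecreasing and $\Upsilon(t)=o(t^p\log t)$ as $t\to\infty$, there is an unobstructed $u\in W^{1,p}(M,N)$ with $\int_M\Upsilon(|Du|)<\infty$ and $\Rel(u)=\infty$.
\item[$(ii)$] If $\gamma$ is a positive function with $\gamma(\varepsilon)=o(\log(1/\varepsilon))$ as $\varepsilon\to0$, there is an unobstructed $u\in W^{1,p}(M,N)$ with $\limsup_{\varepsilon\to0}\Rel(u,\varepsilon)/\gamma(\varepsilon)=\infty$.
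\end{itemize}
\end{proposition}

\begin{proof}
Since $\delta$ is small, there is a bi-Lipschitz coordinate patch in $M$ which is disjoint from all the sets $h_\xi(K_0^{p-1})$. Every map which is constant outside this patch is unobstructed. Fix disjoint cubes $Q_1,Q_2,\dots$ in the patch.

Given large integers $k_i$ and numbers $t_i\in[1/k_i,2^{-i}]$, define $s_i$ by $s_i^{m-p}k_i^p=t_i$. Then
\[
k_i^{-p-1}\le s_i\le k_i^{-p/(m-p)} .
\]
If $k_i$ is large enough, $Q_i$ contains a cube $Q_i'=x_i+s_i[-1,2]^m$. Let $u(x):=u^{k_i}((x-x_i)/s_i)$ on $Q_i'$, and $u:=y_0$ elsewhere. Since $\E(u,Q_i')\le Ct_i$, we have $u\in W^{1,p}(M,N)$. Put $\varepsilon_i:=k_i^{-2m-2}$. The ratio of $\varepsilon_i^p$ to $s_i^mk_i^{-n}$ is at most $1/k_i$, so \eqref{block} gives
\begin{equation}\label{lower}
\Rel(u,\varepsilon_i)\ge c\,t_i\log k_i .
\end{equation}

For $(ii)$, take $t_i:=2^{-i}$, and take $k_i$ so large that $\gamma(\varepsilon_i)\le4^{-i}\log k_i$.

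For $(i)$, take $t_i:=i/\log k_i$, which is admissible for large $k_i$. Then \eqref{lower} gives $\Rel(u)=\infty$. The $L^{p+1/2}$ bound of Lemma \ref{l:block} and the inequality $\log(k_i/s_i)\le(p+2)\log k_i$ imply
\[
\int_{Q_i'}|Du|^p\log(e+|Du|)\le Ct_i\log k_i=Ci .
\]
Choose $T_i$, depending only on $\Upsilon$ and $i$, such that $\Upsilon(t)\le T_i+2^{-i}t^p\log(e+t)$ for all $t\geq 0$. If $k_i$ is so large that $T_is_i^m\le2^{-i}$, then $\int_{Q_i'}\Upsilon(|Du|)\le Ci2^{-i}$. This is summable, and $Du=0$ almost everywhere outside the cubes $Q_i'$.
\end{proof}

\subsection{Final remarks.}\label{final}
The second bound in \eqref{e:main} gives a criterion which requires no higher integrability.

\begin{corollary}\label{c:morrey}
Let $u\in W^{1,p}(M,N)$ satisfy $\Lambda(u)<\infty$. Then $u$ is a weak limit of smooth maps if and only if it is unobstructed. In particular, this holds for every stationary $p$-harmonic map.
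\end{corollary}

\begin{proof}
Use Theorem \ref{t:HL}, and let $\lambda\to\infty$ in \eqref{e:main}. If $u$ is stationary, the monotonicity formula states that $e^{Cr}r^{p-m}\E(u,B_r(x))$ is nondecreasing in $r$, for $r$ below a radius which depends only on $M$. Hence $\Lambda(u)<\infty$.
\end{proof}

All our results hold on the ball, with no topological hypothesis. Identify $\overline{B^m}$ with a hemisphere, and extend $u\in W^{1,p}(B^m,N)$ to $\Sph^m$ by reflection. The extension is unobstructed by Theorem \ref{t:HL}. Theorem \ref{t:main} applies with $\Gamma(t)=Ct$, and by restriction we obtain \eqref{e:main} on $B^m$. Letting $\lambda\to\infty$ gives \eqref{intro}. The examples of Proposition \ref{p:sharp} are local, so they can be placed in the ball as well.

Finally, our optimality statements concern the class of all closed targets. For an individual target the logarithm may be superfluous, as it is when $N$ is $(p-1)$-connected. We do not attempt here to classify the targets for which it is needed.

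\end{document}
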